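\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\ib}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fP}{\mathfrak{P}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\orc}{c}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
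\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Der}{Der}

\title[Ohm-Rush content and $F$-finite covers]{Ohm-Rush content and $F$-finite covers of excellent rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\Gamma$-construction of Hochster and Huneke reduces questions in prime characteristic to the $F$-finite case, provided that the ring is essentially of finite type over a complete local ring. We show that such a reduction exists in general: every quasi-excellent ring of prime characteristic and finite Krull dimension has a faithfully flat map, with regular fibers, to an $F$-finite Noetherian ring of the same dimension. After an \'etale cover of the base, this map is an intersection flat semicontent algebra under which maximal ideals correspond bijectively. On the way we prove that every such ring becomes a quotient of an excellent regular ring after a faithfully flat regular extension. We deduce a converse to Kunz's theorem that $F$-finite rings are excellent, and we identify the big test ideal with the Ohm-Rush content of the test ideal of the cover. Examples show the limits of the statement.
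\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1976, Kunz \cite{Ku} proved that a Noetherian ring of prime characteristic $p$ which is \emph{$F$-finite} (module-finite over its subring of $p$th powers) is excellent and has finite Krull dimension. Much of the theory of Frobenius singularities has since been built for $F$-finite rings. Many excellent rings are not $F$-finite, however. To bring the theory to bear on such a ring $R$, one would like a Noetherian $R$-algebra $S$ such that
\begin{enumerate}
\item $S$ is $F$-finite and faithfully flat over $R$,
\item the fibers of $R\to S$ are regular, so that $S$ is no more singular than $R$, and
\item ideals of $S$ can be read back in $R$, as with a polynomial extension.
\end{enumerate}
The language for the third demand is the content function of Ohm and Rush \cite{OR,Ru}. Epstein and Shapiro \cite{ES1,ES2} introduced semicontent algebras and showed that over a Noetherian ring they are just the flat Ohm-Rush algebras in which primes extend to primes. They also showed how easily this property is lost when a ground field is enlarged \cite[Example 4.10 and Proposition 6.8]{ES2}.

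The standard way to achieve (1) is the $\Gamma$-construction of Hochster and Huneke \cite{HH94} (see also \cite{Mu}). It applies to rings essentially of finite type over a complete local ring, and hence over an excellent local ring. Its fibers need not be reduced, although any finite number of them can be made so. It depends on a coefficient field, which a general excellent ring does not have. Datta, Epstein, Schwede and Tucker \cite[Introduction]{DEST} remark that they know of no analogue even for affinoid algebras. Results outside these classes have therefore been proved one at a time, either through intersection flatness of Frobenius \cite{Sh,DEST,DGT} or by stratifying the spectrum \cite{HY,LM}.

Here we remove the restriction. We show that \emph{every quasi-excellent ring $R$ of characteristic $p$ and finite Krull dimension has a Noetherian algebra $S$ satisfying (1) and (2), which is moreover an intersection flat semicontent algebra over an \'etale cover of $R$} (see Theorem~\ref{thm:main}). To our knowledge, even (1) was not known for an arbitrary excellent regular ring. Finite dimension is necessary by Kunz's theorem. In fact, the existence of such covers for all finite $R$-algebras characterizes the rings in question (see Corollary~\ref{cor:Kunz}).

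There is a second line of antecedents. Gabber \cite[Remark 13.6]{Ga} showed that $F$-finite Noetherian rings are quotients of regular rings, and Lyu \cite{Ly} showed that a quasi-excellent ring of finite dimension has a dualizing complex \'etale locally. We prove that in characteristic $p$ such a ring becomes a quotient of an excellent regular ring after a faithfully flat regular extension (see Theorem~\ref{thm:Cohen}). This is a global substitute for completion and the Cohen structure theorem.

In place of a coefficient field, we adjoin a generic formal arc in $n$ variables, invert the elements of unit content, and then extract roots of the functions that are constant along the arc. Several ideas here are borrowed. Localization at the elements of unit content comes from Nagata's ring $R(X)$ and \cite[Theorem 6.2]{OR}. Borger \cite{Bo} used generic jets to make the residue field of a complete discrete valuation ring perfect, and Kato's relative perfection \cite{Ka} is a related universal construction. For fields, the extraction of roots of constants appears in \cite{Zi}. The main difficulty for us is to keep the rings Noetherian, and this is what the content function does.

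We proceed in the following order. In \S\ref{sec:basics} we collect the facts we cite. In \S\ref{sec:generic} we study a class of semicontent algebras modeled on $R(X)$, with a criterion for them to be Noetherian (Proposition~\ref{pr:noeth}). In \S\ref{sec:diff} we show that the module of differentials of a quasi-excellent ring is, \'etale locally, intersection flat modulo a finitely generated submodule (Theorem~\ref{thm:diff}). The cover is built for regular rings in \S\ref{sec:regular} and in general in \S\ref{sec:singular}, where we also give limiting examples. Finally, \S\ref{sec:test} illustrates its use with test ideals and $F$-jumping numbers.

\section{Basics}\label{sec:basics}

All rings are commutative, $p$ is a prime, and $q=p^e$. We write $\kappa(\p)$ for the residue field at $\p$. A ring is \emph{quasi-excellent} if it is a Noetherian G-ring whose finitely generated algebras have open regular loci. A ring map is \emph{regular} if it is flat with geometrically regular fibers. When we say that a map has \emph{regular fibers}, we mean only that its fibers are regular rings.

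\begin{defn}
Let $M$ be an $R$-module. It is \emph{Ohm-Rush} if for each $f\in M$ there is a smallest ideal $\orc(f)$, the \emph{content} of $f$, with $f\in\orc(f)M$. For $Y\subseteq M$ we then put $\orc(Y):=\sum_{f\in Y}\orc(f)$, so that $Y\subseteq IM$ if and only if $\orc(Y)\subseteq I$.

The module $M$ is \emph{Mittag-Leffler} if $M\otimes\prod_i N_i\to\prod_i(M\otimes N_i)$ is injective for every family of $R$-modules $N_i$. It is \emph{intersection flat} if it is flat and Mittag-Leffler.
\end{defn}

By \cite[Theorem 4.3.1]{DET}, the last notion agrees with that of \cite{HJ}. A faithfully flat Ohm-Rush algebra is \emph{semicontent} if $\orc(fg)_W=\orc(g)_W$ whenever $W\subseteq R$ is multiplicative and $\orc(f)_W=R_W$. Over a Noetherian ring this holds exactly when primes extend to primes, by \cite[Theorem 1.2]{Ru} and \cite[Corollary 4.3]{ES2}.

The next proposition is due to Raynaud and Gruson \cite{RG}; see also \cite[Tag 0599]{St} and \cite{DET}.

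\begin{prop}\label{pr:ML}
Let $R$ be a Noetherian ring.
\begin{enumerate}
\item\label{it:closure} \cite[II.2.1]{RG} Finitely generated modules, projective modules and products of copies of $R$ are Mittag-Leffler. The property passes to direct sums, tensor products, pure submodules, pure extensions, and quotients by finitely generated submodules. A module is Mittag-Leffler if each finite subset lies in a pure Mittag-Leffler submodule.
\item\label{it:bc} \cite[Tags 05A5 and 05CT]{St} The Mittag-Leffler property is preserved by base change and descends along faithfully flat maps. An intersection flat module over an intersection flat $R$-algebra is intersection flat over $R$.
\item\label{it:pp} \cite[II.2.2]{RG} Each finite subset of a Mittag-Leffler module $M$ lies in a pure submodule $F$ that is a direct summand of a direct sum of finitely generated modules.
\item\label{it:smallest} \cite[Tag 059S]{St} A flat module $M$ is Mittag-Leffler if and only if for every finite free $L$ and every $x\in L\otimes M$ there is a smallest submodule $L'\subseteq L$ with $x\in L'\otimes M$.
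\item\label{it:pd} \cite[II.3.2]{RG} Flat modules have projective dimension at most $\dim R$.
\item\label{it:pure} \cite[I.3.1]{RG} If $R$ is local, a map from a finite free module to a flat module is pure as soon as it is injective modulo the maximal ideal.
\end{enumerate}
\end{prop}

\begin{rem}\label{rem:ML}
We will use the following consequences of (\ref{it:pp}). If $R$ is local, then $M$ is separated in the adic topology. If $M$ is flat, then $F$ is projective; hence $M$ is Ohm-Rush, and its content function commutes with base change. If $M$ is flat and $R$ is local, we may take $F$ free of finite rank. If $R$ is henselian local, we may take $F$ finitely generated even when $M$ is not flat. Indeed, indecomposable finitely generated modules then have local endomorphism rings, so $F$ is a direct sum of such modules by \cite{Wa}.

We will also use the \emph{fiber criterion}: over a Noetherian ring, a map of flat modules that is injective after tensoring with every $\kappa(\p)$ is pure. To see this, note that it is injective after tensoring with every $R/\p$, and use prime filtrations.
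\end{rem}

We write $H_i(A,B,W)$ for Andr\'e-Quillen homology \cite{An}. We freely use the Jacobi-Zariski sequence and the compatibility with flat base change and direct limits. For an $\F_p$-algebra $A$, put $\Omega_A:=\Omega_{A/\F_p}$ and $H_1(A,W):=H_1(\F_p,A,W)$. If $A=P/J$ with $P$ a polynomial ring over $\F_p$, then
\[
H_1(A,W)=\ker(J\otimes_PW\to\Omega_P\otimes_PW).
\]
In particular $H_1(A,W)$ maps onto $\Tor_1^A(\Omega_A,W)$.

\begin{prop}\label{pr:facts}
Let all rings below be Noetherian.
\begin{enumerate}
\item\label{it:Andre} \cite[Suppl\'ement]{An} A map $A\to B$ is regular if and only if $H_1(A,B,-)=0$. In this case $H_2(A,B,-)=0$ and $\Omega_{B/A}$ is flat. In particular, for a regular $\F_p$-algebra $A$, we have $H_1(A,-)=0$ and $\Omega_A$ is flat. For any local $\F_p$-algebra $(A,\m,\kappa)$, the map $\m/\m^2\to\Omega_A\otimes\kappa$ is injective.
\item\label{it:RA} \cite{Ra,An2} If $A\to B$ is a regular map of reduced $\F_p$-algebras, then $A^{1/p}\otimes_AB\to B^{1/p}$ is faithfully flat.
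\item\label{it:Jac} \cite[Theorem 30.10]{Mat} If $\fP$ is a prime of height $h$ in a power series ring $P$ over a field, there are $\delta_1,\dots,\delta_h\in\Der(P)$ and $g_1,\dots,g_h\in\fP$ with $\det(\delta_ig_j)\notin\fP$.
\item\label{it:miracle} \cite[Theorem 23.1]{Mat} A purely inseparable extension of regular rings is faithfully flat.
\item\label{it:open} \cite[Theorem 24.2]{Mat} A subset $O$ of $\Spec A$ is open if it is stable under generization and contains a nonempty open subset of $V(\p)$ for each $\p\in O$.
\item\label{it:Gabber} (Gabber; see \cite[Main Theorem 1]{KS}) If $A$ is $I$-adically complete and $A/I$ is quasi-excellent, then $A$ is quasi-excellent.
\end{enumerate}
\end{prop}

\begin{lemma}\label{lem:kernel}
If $A\to B$ is a surjection of Noetherian $\F_p$-algebras, then the kernel of $H_1(A,B)\to H_1(B,B)$ is finitely generated.
\end{lemma}

\begin{proof}
Write $A=P/J$ and $B=P/\ia$, with $\ia=J+(g_1,\dots,g_r)$. The kernel embeds in the $A$-module $\ia^2/\ia J$, which is generated by the products $g_ig_j$.
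\end{proof}

\section{Generic extensions and the Noetherian property}\label{sec:generic}

This section isolates the features of $R\to R(X)$ that we need, and shows that they survive arbitrary direct limits. Here $R$ is a Noetherian ring of any characteristic.

\begin{defn}\label{def:generic}
An $R$-algebra $S$ is a \emph{generic extension} of $R$ if
\begin{enumerate}
\item[(a)] $S$ is Noetherian, and intersection flat over $R$,
\item[(b)] $\p S$ is prime for every $\p\in\Spec R$, and
\item[(c)] every maximal ideal of $S$ has the form $\m S$ with $\m\in\Max R$.
\end{enumerate}
It is \emph{strongly generic} if in addition $R\to S$ is regular and $\Omega_{S/R}$ is an intersection flat $S$-module.
\end{defn}

A generic extension is faithfully flat and semicontent. Since $\hgt\m S=\hgt\m$, it has the same dimension as $R$. Both classes are closed under composition and under passage to $R/I\to S/IS$, by Proposition~\ref{pr:ML}(\ref{it:closure},\ref{it:bc}).

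\begin{prop}\label{pr:noeth}
Let $S$ be an Ohm-Rush $R$-algebra satisfying \textup{(b)} and \textup{(c)}. If $S_{\m S}$ is Noetherian for all $\m\in\Max R$, then $S$ is Noetherian.
\end{prop}

\begin{proof}
Every $S_{\q S}$ is Noetherian, being a localization of some $S_{\m S}$. Fix an ideal $J$ of $S$. Call a subset $Z$ of $\Spec R$ \emph{good} if there is a finitely generated ideal $J_0\subseteq J$ with $J_0S_{\q S}=JS_{\q S}$ for all $\q\in Z$. By (c), it suffices to show that $\Spec R$ is good. Finite unions of good sets are good. So by Noetherian induction we need only find a good nonempty open subset of each $V(\p)$.

Choose $J_0$ with $J_0S_{\p S}=JS_{\p S}$. The associated graded ring $G:=\operatorname{gr}_\p(S/J_0)$ is a finitely generated algebra over the domain $S/\p S$. Generic freeness holds over any domain \cite[Tag 051T]{St}, so there is some $g\in S\setminus\p S$ such that $G_g$ is free over $(S/\p S)_g$. The kernel of $G\to\operatorname{gr}_\p(S/J)$ is torsion by the choice of $J_0$, and hence vanishes once $g$ is inverted. Thus for $\q\supseteq\p$ with $g\notin\q S$, we get
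\[
(J/J_0)_{\q S}\subseteq\bigcap_m\p^m(S/J_0)_{\q S}=0
\]
by Krull's intersection theorem. These primes $\q$ form the set $V(\p)\setminus V(\orc(g))$, which is open in $V(\p)$ and contains $\p$.
\end{proof}

We check the local hypothesis by means of \cite[$0_{\mathrm{III}}$, 10.3.1.3]{EGA}: a direct limit of Noetherian local rings is Noetherian if the transition maps are flat and extend maximal ideals to maximal ideals.

\begin{prop}\label{pr:limit}
Let $S$ be a direct limit of generic extensions $S_\alpha$ of $R$, with flat transition maps. Then $S$ is a generic extension of $R$. If the $S_\alpha$ are strongly generic and the transition maps are regular, then $S$ is strongly generic.
\end{prop}

\begin{proof}
The transition maps are faithfully flat by (b) and (c). So each $S_\alpha$ is pure in $S$, and $S$ is intersection flat. Condition (b) is clear. Suppose that an ideal $J$ of $S$ lies in no $\m S$. Then $\orc(J)=R$, so $\orc(f_1)+\dots+\orc(f_r)=R$ for some $f_i\in J$. The $f_i$ lie in some $S_\alpha$, and no $\m S_\alpha$ contains them all. Hence $J=S$, which proves (c). The ring $S_{\m S}=\varinjlim(S_\alpha)_{\m S_\alpha}$ is Noetherian, so Proposition~\ref{pr:noeth} applies.

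In the second situation, the vanishing of $H_1(R,S_\alpha,-)$ passes to the limit, and $\Omega_{S/R}$ is the directed union of the pure submodules $\Omega_{S_\alpha/R}\otimes S$.
\end{proof}

Our basic examples arise from exact sequences
\[
\xi:\quad 0\to R\to E\to M\to0
\]
with $M$ intersection flat. Let $\epsilon\in E$ be the image of $1$, and put $R[\xi]:=\Sym(E)/(\epsilon-1)$. Thus $R$-algebra maps $R[\xi]\to A$ correspond to linear maps $E\to A$ that send $\epsilon$ to $1$. Let $R(\xi)$ be the localization of the polynomial ring $B:=R[\xi][X]$ at $W:=B\setminus\bigcup_{\m\in\Max R}\m B$. The proof below shows that each $\m B$ is prime, so that $W$ is multiplicative.

\begin{prop}\label{pr:basic}
The algebra $S:=R(\xi)$ is a strongly generic extension of $R$. The sequence $\xi\otimes S$ splits, and $\Omega_{S/R}\cong(M\oplus R)\otimes S$.
\end{prop}

\begin{proof}
The sequence $\xi$ is pure, so $E$ is intersection flat. Any finite subset of the flat module $\Sym^jE$ comes from $\Sym^jF$ for some pure projective $F\subseteq E$, and $\Sym^jF\to\Sym^jE$ is pure by the fiber criterion. So $\Sym^jE$ is intersection flat. As a module, $R[\xi]$ is the direct limit of the $\Sym^jE$ under multiplication by $\epsilon$. These maps are again pure by the fiber criterion. Hence $R[\xi]$ and $B$ are intersection flat.

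The fibers of $B$ are polynomial rings over fields, so $\p B$ is prime for all $\p$. Each $w\in W$ is nonzero in every fiber, so multiplication by $w$ is a pure map of $R$-modules $B\to B$. Therefore $S=\bigcup_ww^{-1}B$ is intersection flat, and it satisfies (b).

If an ideal $J$ of $B$ lies in no $\m B$, choose $f_1,\dots,f_r\in J$ with $\sum\orc(f_i)=R$. For large $N$, the element $\sum f_iX^{iN}$ of $J$ has content $R$, so it lies in $W$. This gives (c).

Now localize $R$ at $\m$. Then $E$ is the directed union of its pure finite free submodules containing $\epsilon$. So $B$ is a directed union of polynomial rings in finitely many variables, each a polynomial ring over the earlier ones. It follows that $S_{\m S}$ is Noetherian and that $H_1(R,S,-)=0$. Thus $S$ is Noetherian by Proposition~\ref{pr:noeth}, and $R\to S$ is regular. The last two assertions are immediate from the definition of $B$.
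\end{proof}

Iterating this construction makes Ext modules vanish, in the spirit of \cite{ET}.

\begin{prop}\label{pr:saturate}
Suppose $\dim R<\infty$, and let $\lambda$ be an infinite cardinal. There is a strongly generic extension $S$ of $R$ with the following property. If $M$ is an intersection flat $S$-module with at most $\lambda$ generators, or if $M=\Omega_{S/R}$, then $\Ext^i_S(M,N)=0$ for all $i\geq1$ and all finitely generated $S$-modules $N$.
\end{prop}

\begin{proof}
Call a module \emph{small} if it has at most $\lambda$ generators, and call a sequence $\xi$ as above small if $M$ is. Over a Noetherian ring, submodules of small modules are small.

By a \emph{tower} we mean a well-ordered chain of rings $R_\alpha$, with $R_{\alpha+1}=R_\alpha(\xi_\alpha)$ for a small sequence $\xi_\alpha$ over $R_\alpha$, and with unions taken at limit ordinals. By Propositions~\ref{pr:limit} and~\ref{pr:basic} and transfinite induction, all maps in a tower that starts at a Noetherian ring are strongly generic.

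Given a Noetherian ring $A$, well-order the isomorphism classes of small sequences over $A$ and use their base changes one after another. This gives a tower from $A$ to a ring $A^+$ over which they all split. Set $R^{(0)}:=R$ and $R^{(\nu+1)}:=(R^{(\nu)})^+$, take unions at limits, and let $S:=R^{(\lambda^+)}$. Then $S$ is the top of a tower $(R_\alpha)$ starting at $R$.

Let $\xi$ be a small sequence over $S$. The module $E$ has a presentation with at most $\lambda$ generators and relations, with $\epsilon$ among the generators. Since $\lambda^+$ is a regular cardinal, the coefficients of the relations lie in some $R^{(\nu)}$. By faithfully flat descent, $\xi$ is then the base change of a small sequence over $R^{(\nu)}$. So $\xi$ splits. Thus $\Ext^1_S(M,S)=0$ for every small intersection flat $M$.

The syzygies of such an $M$ are again small and intersection flat, so $\Ext^i_S(M,S)=0$ for all $i\geq1$. If $0\to N'\to S^r\to N\to0$ is exact, it follows that $\Ext^i_S(M,N)\cong\Ext^{i+1}_S(M,N')$ for $i\geq1$. As $M$ has finite projective dimension by Proposition~\ref{pr:ML}(\ref{it:pd}), all these modules vanish.

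Finally, $\Omega_{S/R}$ is the union of the continuous chain of submodules $\Omega_{R_\alpha/R}\otimes S$. The factors $\Omega_{R_{\alpha+1}/R_\alpha}\otimes S$ are small and intersection flat. Eklof's lemma \cite[Lemma 1]{ET} says that the vanishing of $\Ext^1(-,Y)$ passes from the factors of such a chain to its union. Apply it to the cosyzygies $Y$ of $N$.
\end{proof}

\section{Differentials of quasi-excellent rings}\label{sec:diff}

From now on, all rings have characteristic $p$. We want to feed modules of differentials into the construction of \S\ref{sec:generic}, so we must know how far they are from being intersection flat. The local link between formal fibers and separatedness of differentials goes back to Brezuleanu and Radu \cite{BR}. For the global statement we work along one irreducible closed set at a time, as in \cite{HY,LM,DEST}.

\begin{defn}
A module $M$ over a Noetherian domain $A$ is \emph{tame} if for every finitely generated $N\subseteq M$ there is some nonzero $c\in A$ such that $(M/N)_c$ is flat.
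\end{defn}

Finitely generated modules are tame. Tameness passes to extensions and to quotients by finitely generated submodules, and it can be checked after inverting a nonzero element. The second part of the next lemma is a form of the local-to-global principle of \cite{DET}.

\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item An intersection flat module over a Noetherian domain is tame.
\item Let $M$ be a flat module over a Noetherian ring $R$. If for every prime $\p$ the module $M_\p$ is Mittag-Leffler over $R_\p$ and $M/\p M$ is tame over $R/\p$, then $M$ is intersection flat.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $N$ in a pure projective submodule $F$. Then $M/F$ is flat, and $F/N$ is a summand of the direct sum of a free module and a finitely generated one.

(2) Given $y_1,\dots,y_r\in M$, let $O$ be the set of primes $\p$ such that the $y_i$ are linearly independent in $M\otimes\kappa(\p)$. It is stable under generization by Proposition~\ref{pr:ML}(\ref{it:pure}). If $\p\in O$, then $(R/\p)^r\to M/\p M$ is injective, and its cokernel is flat over a nonempty open subset of $V(\p)$. That subset lies in $O$. Hence $O$ is open.

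Now let $x\in L\otimes M$ with $L$ finite free, and let $\p$ be a prime. By Remark~\ref{rem:ML}, over $R_\p$ we may write $x=\sum l_i\otimes y_i$ with the $y_i\in M$ independent at $\p$. Both the equation and the independence hold on some neighborhood $\Spec R_c$ of $\p$, where the $y_i$ are therefore a basis of a pure submodule. So over any localization of $R_c$, the $l_i$ span the smallest submodule $L'$ with $x\in L'\otimes M$. These submodules glue, and Proposition~\ref{pr:ML}(\ref{it:smallest}) applies.
\end{proof}

\begin{lemma}\label{lem:generictame}
If $A$ is a quasi-excellent domain, then $A^{1/p}$ and $\Omega_A$ are tame. If $R$ is quasi-excellent and $\p\in\Spec R$, then $\Omega_R/\p\Omega_R$ is tame over $R/\p$.
\end{lemma}

\begin{proof}
Let $K$ be the fraction field of $A$, and let $a_1,\dots,a_m\in A$. Choose $u_1,\dots,u_r\in A$ that are $p$-independent in $K$, with all $a_i\in K^p(u_1,\dots,u_r)$. Put
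\[
B:=A[u_1^{1/p},\dots,u_r^{1/p}]\cong A[z_1,\dots,z_r]/(z_1^p-u_1,\dots,z_r^p-u_r).
\]
After inverting a nonzero element of $A$, we may assume that $A$ and $B$ are regular and that all $a_i\in A^p[u_1,\dots,u_r]$. Then $B$ contains the $a_i^{1/p}$, and $F:=\sum A\,du_j$ contains the $da_i$. Since $B$ and $F$ are finitely generated, it is enough to show that $A^{1/p}/B$ and $\Omega_A/F$ are flat.

The first is flat because $B\to A^{1/p}$ is faithfully flat, by Proposition~\ref{pr:facts}(\ref{it:miracle}). For the second, let $\q\in\Spec A$, and let $\fP$ be the prime of $A[z]$ over $\q$ that contains the $z_j^p-u_j$. As $B$ is regular, these $r$ elements are part of a regular system of parameters at $\fP$. Their differentials $-du_j$ are therefore independent in $\Omega_{A[z]}\otimes\kappa(\fP)$, and hence in $\Omega_A\otimes\kappa(\q)$. By the fiber criterion, $F$ is pure in the flat module $\Omega_A$.

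The last assertion follows from the exact sequence $\p/\p^2\to\Omega_R/\p\Omega_R\to\Omega_{R/\p}\to0$.
\end{proof}

We will need the following consequence. It is proved in \cite{DEST,DGT} for local rings and for several kinds of Tate algebras, and the local step below is taken from \cite{DEST}.

\begin{cor}\label{cor:Frob}
If $R$ is excellent and regular, then $R^{1/q}$ is intersection flat over $R$.
\end{cor}

\begin{proof}
By Proposition~\ref{pr:ML}(\ref{it:bc}) we may take $q=p$. The module $R^{1/p}$ is flat, and we verify the hypotheses of Lemma~\ref{lem:tame}(2).

Let $P=k[\![x_1,\dots,x_d]\!]$ be the completion of $R_\p$. The $k$-vector space $k^{1/p}$ is a summand of a product of copies of $k$, so $k^{1/p}[\![x]\!]$ is a summand of a product of copies of $P$. Since $P^{1/p}$ is finite free over $k^{1/p}[\![x]\!]$, it is Mittag-Leffler over $P$. It contains $R_\p^{1/p}\otimes P$ as a pure submodule by Proposition~\ref{pr:facts}(\ref{it:RA}). So $R_\p^{1/p}$ is Mittag-Leffler by descent.

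Next, put $A:=R/\p$ and filter $R^{1/p}/\p R^{1/p}$ by the powers of $\p^{1/p}$. There are finitely many factors, each a finitely generated $A^{1/p}$-module. They become free over $A^{1/p}$ after inverting a nonzero element of $A$, so they are tame over $A$.
\end{proof}

\begin{lemma}\label{lem:power}
If $P=k[\![x_1,\dots,x_d]\!]$, then $\Omega_P$ is intersection flat.
\end{lemma}

\begin{proof}
It suffices to show that the natural map of flat modules $\Omega_P\to\prod_{\delta\in\Der(P)}P$ is pure. So let $\p$ be a prime and let $\omega\in\Omega_P$ be nonzero in $\Omega_P\otimes\kappa(\p)$. By the fiber criterion, we must find $\delta\in\Der(P)$ with $\delta(\omega)\notin\p$. If $\p$ is the maximal ideal $\m$, then $\Omega_P\otimes k=\Omega_k\oplus\bigoplus k\,dx_i$. We may then use a partial derivative, or a derivation of $k$ applied to coefficients.

Suppose $\p\neq\m$, and let $f_1,\dots,f_h\in\p$ be a regular system of parameters of $P_\p$. In $\Omega_P\otimes\kappa(\p)$, the element $\omega$ is a linear combination of the $df_i$ and of $du_1,\dots,du_r$, for some $u_j\in P$ that are $p$-independent in $\kappa(\p)$. Multiplying the $u_j$ by the $p$th power of an element of $\m\setminus\p$, we may assume $u_j\in\m$. Put
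\[
P':=P[\![z_1,\dots,z_r]\!],\qquad\fP:=\p P'+(z_1^p-u_1,\dots,z_r^p-u_r).
\]
Then $P'/\fP=(P/\p)[u_1^{1/p},\dots,u_r^{1/p}]$. So $\fP$ is a prime of height $h+r$, and the $f_i$ and $z_j^p-u_j$ form a regular system of parameters at $\fP$. By Proposition~\ref{pr:facts}(\ref{it:Jac}), there are derivations $\delta_1,\dots,\delta_{h+r}$ of $P'$ such that the square matrix $(\delta_kf_i\mid\delta_ku_j)$ is invertible over $\kappa(\fP)$. Hence $\delta_k(\omega)\notin\p P'$ for some $k$. Write $\delta_k|_P=\sum_\alpha z^\alpha\delta_{k,\alpha}$ with $\delta_{k,\alpha}\in\Der(P)$. Then $\delta_{k,\alpha}(\omega)\notin\p$ for some $\alpha$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $R$ be a local G-ring. Then $\Omega_R\otimes\widehat R\cong E/N$, where $E$ is an intersection flat $\widehat R$-module and $N$ is a finitely generated submodule. In particular $\Omega_R$ is Mittag-Leffler. Moreover $H_1(R,W)$ is finitely generated whenever $W$ is.
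\end{lemma}

\begin{proof}
Write $\widehat R=P/I$ with $P$ as in Lemma~\ref{lem:power}. Then $\Omega_{\widehat R}=(\Omega_P\otimes\widehat R)/N$, where $N$ is the image of $I/I^2$. Since $R\to\widehat R$ is regular, the sequence
\[
0\to\Omega_R\otimes\widehat R\to\Omega_{\widehat R}\to\Omega_{\widehat R/R}\to0
\]
is exact with flat last term. So we may take for $E$ the kernel of $\Omega_P\otimes\widehat R\to\Omega_{\widehat R/R}$, which is a pure submodule. The second assertion follows by descent. So does the third, since the Jacobi-Zariski sequences give injections $H_1(R,W)\otimes\widehat R\to H_1(\widehat R,\widehat W)\to I\otimes_P\widehat W$.
\end{proof}

\begin{lemma}\label{lem:H1}
If $R$ is quasi-excellent and $W$ is a finitely generated $R$-module, then $H_1(R,W)$ and $\Tor_1^R(\Omega_R,W)$ are finitely generated.
\end{lemma}

\begin{proof}
It is enough to treat $H:=H_1(R,W)$. By prime filtrations and Noetherian induction, we may assume that $W=A:=R/\p$ and that the claim holds for modules with smaller support. Choose $c\notin\p$ with $A_c$ regular. Then $H_1(A_c,A_c)=0$, so $H_c$ is finitely generated over $R_c$ by Lemma~\ref{lem:kernel}. Also $H/cH$ embeds in $H_1(R,A/cA)$, so it is finitely generated. Choose a finitely generated $H'\subseteq H$ with $H'_c=H_c$ and $H'+cH=H$. At a prime $\q$ containing $c$, the module $H_\q$ is finitely generated by Lemma~\ref{lem:local}, so $H'_\q=H_\q$ by Nakayama's lemma. Hence $H'=H$.
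\end{proof}

\begin{thm}\label{thm:diff}
Let $R$ be a Noetherian ring of characteristic $p$.
\begin{enumerate}
\item\label{it:d1} If $R$ is quasi-excellent, there are a faithfully flat \'etale $R$-algebra $R'$ and a finitely generated $Q\subseteq\Omega_{R'}$ such that $\Omega_{R'}/Q$ is intersection flat.
\item\label{it:d2} If $\Omega_R/Q$ is intersection flat for some finitely generated $Q$, then $R$ is quasi-excellent, and so is every strongly generic extension of $R$.
\item\label{it:d3} If $R$ is regular, then it is excellent if and only if $\Omega_R$ is intersection flat.
\end{enumerate}
\end{thm}

\begin{proof}
Proof of (\ref{it:d1}): \'Etale maps are open and we may take finite products. So it suffices to find a suitable \'etale neighborhood of a given prime $\p$. Let $R^h$ and $\widehat R$ be the henselization and the completion of $R_\p$. By Lemma~\ref{lem:local}, $\Omega_{R^h}=\Omega_R\otimes R^h$ is Mittag-Leffler and $\Omega_{R^h}\otimes\widehat R=E/N$.

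By Remark~\ref{rem:ML}, there is a pure finite free $F\subseteq E$ containing $N$, and there is a pure finitely generated $Q^h\subseteq\Omega_{R^h}$ with $Q^h\otimes\widehat R\supseteq F/N$. The image of $Q^h\otimes\widehat R$ in the flat module $E/F$ is pure. So $(\Omega_{R^h}/Q^h)\otimes\widehat R$ is flat. The generators of $Q^h$ are defined over some \'etale neighborhood $(R',\p')$ of $\p$, where they span a submodule $Q$. Then $M:=\Omega_{R'}/Q$ is flat at $\p'$.

Since $R'$ is quasi-excellent, Lemmas~\ref{lem:generictame}, \ref{lem:local} and~\ref{lem:H1} give the following for every prime $\q$ of $R'$.
\begin{enumerate}
\item[(i)] $M_\q$ is Mittag-Leffler, and its base change to $\widehat{R'_\q}$ has the form $E'/N'$ with $E'$ flat and $N'$ finitely generated.
\item[(ii)] $M/\q M$ is tame over $R'/\q$.
\item[(iii)] $\Tor_1^{R'}(M,R'/\q)$ is finitely generated.
\end{enumerate}
If $\Tor_1^{R'}(M,\kappa(\q))=0$, then minimal generators of $N'$ are independent in $E'\otimes\kappa(\q)$. So $N'$ is pure in $E'$, and $M_\q$ is flat.

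We claim that the flat locus of $M$ is open. It is stable under generization. Suppose $M_\q$ is flat, and put $A:=R'/\q$. By (ii) and (iii), after inverting an element outside $\q$, the module $M/\q M$ is $A$-flat and $\Tor_1^{R'}(M,A)=0$. For every residue field $\kappa$ of $A$, the exact sequence
\[
\Tor_1^{R'}(M,A)\otimes\kappa\to\Tor_1^{R'}(M,\kappa)\to\Tor_1^A(M/\q M,\kappa)
\]
then shows that $\Tor_1^{R'}(M,\kappa)=0$. The claim follows from Proposition~\ref{pr:facts}(\ref{it:open}). After shrinking $\Spec R'$ around $\p'$, the module $M$ is thus flat, and it is intersection flat by Lemma~\ref{lem:tame}(2).

Proof of (\ref{it:d2}): If $S$ is strongly generic over $R$, then $\Omega_S/(Q\otimes S)$ is an extension of $\Omega_{S/R}$ by $(\Omega_R/Q)\otimes S$. So $S$ satisfies the same hypothesis, and we need only treat $R$. Note that $\Omega_R$ is Mittag-Leffler.

To see that $R$ is a G-ring, we may assume that $(R,\m)$ is local. For a finitely generated $\widehat R$-module $W$, put $\Phi(W):=H_1(R,\widehat R,W)$. There is an exact sequence
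\[
H_1(\widehat R,W)\to\Phi(W)\to\Omega_R\otimes_RW\to\Omega_{\widehat R}\otimes_{\widehat R}W.
\]
By flat base change $\Phi(R/\m)=0$, so $\Phi$ vanishes on modules of finite length. Applying this to each $W/\m^jW$, we see that the kernel of the last map lies in $\bigcap_j\m^j(\Omega_R\otimes W)$. This intersection is zero, since $\Omega_R\otimes W$ is Mittag-Leffler over $\widehat R$. So $\Phi(W)$ is a quotient of $H_1(\widehat R,W)$, and it is finitely generated by Lemma~\ref{lem:local}. If $x\in\m\widehat R$ is a nonzerodivisor on $W$, then $\Phi(W)/x\Phi(W)$ embeds in $\Phi(W/xW)$. Prime filtrations, induction on dimension and Nakayama's lemma now give $\Phi=0$. Thus $R\to\widehat R$ is regular.

By \cite[Tag 07PC]{St}, it remains to show that any domain $A$ finite over $R$ is regular on a nonempty open set. The module $\Omega_R\otimes A$ is tame by Lemma~\ref{lem:tame}(1), and $\Omega_A$ is a quotient of some $(\Omega_R\otimes A)\oplus A^m$ by a finitely generated submodule. So $\Omega_A$ is tame, and in particular flat on a nonempty open set. Localize $A$ at a point of that set.

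Since $A$ is a G-ring, $\widehat A$ is reduced and $\Omega_{\widehat A}$ is flat. Write $\widehat A=P/I$, where $(P,\n)$ is a power series ring and $I\subseteq\n^2$. The image of $I/I^2$ in $\Omega_P\otimes\widehat A$ is finitely generated, pure, and contained in $\n(\Omega_P\otimes\widehat A)$. So it is zero. If $\q$ is a minimal prime of $I$, then $I_\q=\q P_\q$, and $I_\q/I_\q^2$ embeds in $\Omega_P\otimes\kappa(\q)$. Hence $\q=0$, so $I=0$ and $A$ is regular.

Proof of (\ref{it:d3}): Here $\Omega_R$ is flat. One direction is (\ref{it:d2}), and the other follows from Lemmas~\ref{lem:tame}(2), \ref{lem:generictame} and~\ref{lem:local}.
\end{proof}

\section{Covers of regular rings}\label{sec:regular}

We now construct the cover when the base is regular. An excellent regular ring does not come with any useful derivations, so we first adjoin them generically.

Let $w=(w_1,\dots,w_n)$. An \emph{iterative derivation} of a ring $V$ is a ring map
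\[
\phi:V\to V[\![w]\!],\qquad\phi(a)=\sum_{\beta\in\N^n}D^{(\beta)}(a)w^\beta,
\]
with $D^{(0)}=\mathrm{id}$ and $D^{(\beta)}D^{(\gamma)}=\binom{\beta+\gamma}{\beta}D^{(\beta+\gamma)}$. The last condition says that applying $\phi$ to the coefficients of $\phi(a)$, with new variables $w'$, yields $\phi(a)(w+w')$. It is an equality of ring maps, so it can be checked on generators. An iterative derivation extends to every localization of $V$. We write $D_i(a)$ for the coefficient of $w_i$ in $\phi(a)$; each $D_i$ is a derivation.

\begin{prop}\label{pr:arcs}
Let $T$ be an excellent regular ring, and let $n\geq\dim T$ be a positive integer. There are a strongly generic extension $V$ of $T$, elements $t_1,\dots,t_n\in V$, and an iterative derivation $\phi$ of $V$ such that
\begin{enumerate}
\item $\phi(t_i)=t_i+w_i$ for all $i$, and
\item\label{it:rank} if $\fP\in\Spec V$ lies over $\p$, and $f_1,\dots,f_h\in\p$ is a regular system of parameters of $T_\p$, then the matrix $(D_if_j)$ has rank $h$ modulo $\fP$.
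\end{enumerate}
\end{prop}

\begin{proof}
List the nonconstant monomials in $z=(z_1,\dots,z_n)$ as $\mu_1,\mu_2,\dots$ in order of nondecreasing degree, and put $\ia_j:=(\mu_{j+1},\mu_{j+2},\dots)$. Let $B_j$ be the ring that represents the functor $A\mapsto\Hom(T,A[z]/\ia_j)$ on $\F_p$-algebras. Then $B_0=T$ and $B_n=\Sym_T(\Omega_T^{\oplus n})$. The ring $B:=\varinjlim B_j$ represents $A\mapsto\Hom(T,A[\![z]\!])$. It is generated by the coefficients $f_\alpha$ of the universal map $f\mapsto\sum_\alpha f_\alpha z^\alpha$, and $f_0=f$.

We construct strongly generic extensions $T=V_0\to V_1\to\cdots$ such that $V_j$ is a localization of $B_j[X_1,\dots,X_j]$. Suppose $C:=V_j$ is given. Write $T=P/J$ with $P$ a polynomial ring over $\F_p$, and lift the universal map $T\to C[z]/\ia_j$ to $\psi:P\to C[z]/\ia_{j+1}$. On $J$ we have $\psi=\eta\cdot\mu_{j+1}$ for a $T$-linear map $\eta:J/J^2\to C$. Since $T$ is regular, the sequence
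\[
0\to J/J^2\otimes C\to\Omega_P\otimes C\to\Omega_T\otimes C\to0
\]
is exact. Pushing it out along $\eta$ gives a sequence $\xi:0\to C\to E\to\Omega_T\otimes C\to0$, whose last term is intersection flat by Theorem~\ref{thm:diff}(\ref{it:d3}).

For a $C$-algebra $A$, the lifts of $P\to A[z]/\ia_j$ to $A[z]/\ia_{j+1}$ are the maps $\psi-\delta\cdot\mu_{j+1}$, where $\delta:P\to A$ is a derivation. Such a lift factors through $T$ exactly when $\delta$ agrees with $\eta$ on $J$. These derivations correspond to the linear maps $E\to A$ with $\epsilon\mapsto1$. Therefore $C\otimes_{B_j}B_{j+1}\cong C[\xi]$, and we may take $V_{j+1}:=C(\xi)$ by Proposition~\ref{pr:basic}.

By Proposition~\ref{pr:limit}, $V:=\varinjlim V_j$ is strongly generic over $T$. It is a localization of $B[X_1,X_2,\dots]$. The universal property of $B$ gives a map $\phi:B\to B[\![w]\!]$ with
\[
\sum_\alpha\phi(f_\alpha)z^\alpha=\sum_\alpha f_\alpha(z+w)^\alpha\qquad\text{for all }f\in T,
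\]
and this formula shows that $\phi$ is iterative. Put $t_i:=X_i$ and $\phi(X_i):=X_i+w_i$ for $i\leq n$, put $\phi(X_i):=X_i$ for $i>n$, and extend $\phi$ to $V$.

It remains to prove (\ref{it:rank}), where we may assume $h\geq1$. Note that $h\leq n$. The $df_j$ are independent in $\Omega_T\otimes\kappa(\p)$. So the $nh$ elements $y_{ij}:=D_if_j$ are among the variables of the polynomial ring $B_n\otimes\kappa(\p)$. As $V$ is flat over $B_n$, the ring $V_\fP/\p V_\fP$ is flat over $\kappa(\p)[y_{ij}]$. The maximal minors of a generic $n\times h$ matrix generate an ideal of height $n-h+1$. If they all lay in $\fP$, going down would give
\[
\hgt\fP=h+\dim V_\fP/\p V_\fP\geq n+1.
\]
This is impossible, since $\dim V=\dim T\leq n$.
\end{proof}

The following form of Cartier descent is standard. We give the short proof.

\begin{lemma}\label{lem:constants}
Let $\phi$ be an iterative derivation of $V$ with $\phi(t_i)=t_i+w_i$ for all $i$. For $q=p^e$, let $C_e$ be the subring of those $a\in V$ with $\phi(a)\equiv a$ modulo $(w_1^q,\dots,w_n^q)$. Then $V$ is free over $C_e$ on the monomials $t^\alpha$ with $\alpha\in\Lambda:=\{0,\dots,q-1\}^n$.
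\end{lemma}

\begin{proof}
For $c\in C_e$ and $\gamma\in\Lambda$ we have $D^{(\gamma)}(ct^\alpha)=\binom{\alpha}{\gamma}ct^{\alpha-\gamma}$. Given a nontrivial relation $\sum c_\alpha t^\alpha=0$, choose $\alpha$ of largest degree with $c_\alpha\neq0$. Applying $D^{(\alpha)}$ gives $c_\alpha=0$, a contradiction.

Now let $0\neq a\in V$, and choose $\alpha\in\Lambda$ of largest degree with $c:=D^{(\alpha)}a\neq0$. For $0\neq\beta\in\Lambda$ we have $D^{(\beta)}c=\binom{\alpha+\beta}{\beta}D^{(\alpha+\beta)}a$. This vanishes by the choice of $\alpha$ if $\alpha+\beta\in\Lambda$, and otherwise because $p$ divides the binomial coefficient. So $c\in C_e$. Replacing $a$ by $a-ct^\alpha$ kills $D^{(\alpha)}a$, and among the other $\gamma\in\Lambda$ it changes $D^{(\gamma)}a$ only in smaller degrees. After finitely many steps we reach $0$.
\end{proof}

\begin{thm}\label{thm:regular}
Let $T$ be an excellent regular ring of characteristic $p$, and let $n\geq\dim T$ be a positive integer. Then $T$ has a generic extension $U$ with regular fibers such that $U$ is a regular ring with a $p$-basis of $n$ elements. In particular $U$ is $F$-finite.
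\end{thm}

\begin{proof}
Take $V$, $t$ and $\phi$ from Proposition~\ref{pr:arcs}. The ring $V$ is regular, and it is excellent by Theorem~\ref{thm:diff}(\ref{it:d2}). With $C_e$ as in Lemma~\ref{lem:constants}, put
\[
U_e:=C_e^{1/q}\subseteq V^{1/q},\qquad U:=\bigcup_eU_e.
\]
Here $U_0=V$, and $U_e\subseteq U_{e+1}$ because $C_e^p\subseteq C_{e+1}$. Since $V$ is free over $C_e$, the ring $U_e\cong C_e$ is Noetherian and regular. So $U_e\to U_{e+1}$ is flat by Proposition~\ref{pr:facts}(\ref{it:miracle}). Moreover $U_e$ is a direct summand of $V^{1/q}$ as a $U_e$-module, and hence as a $V$-module. By Corollary~\ref{cor:Frob} it is intersection flat over $V$, and therefore over $T$.

We have $C_{e+1}[t_1^q,\dots,t_n^q]\subseteq C_e$. By Lemma~\ref{lem:constants}, $V$ is free over both rings on the same basis, so they are equal. Taking $q$th roots, we get
\[
U_e=\bigoplus_{0\leq\alpha_i<p}U_{e+1}^p\,t^\alpha.
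\]
Passing to the union shows that $t_1,\dots,t_n$ is a $p$-basis of $U$. The derivations $\partial_i:=\partial/\partial t_i$ of $U$ preserve each $U_e$. On $V=C_1[t]$ they agree with the $D_i$, since both kill $C_1=U_1^p$ and they agree on the $t_j$.

We claim that if $Y$ is a regular ring between $V$ and $U$ that is stable under the $\partial_i$, then the fibers of $T\to Y$ are regular. Let $\fP\in\Spec Y$ lie over $\p\in\Spec T$, and let $f_1,\dots,f_h\in\p$ be a regular system of parameters of $T_\p$. By Proposition~\ref{pr:arcs}(\ref{it:rank}), the matrix $(\partial_if_j)$ has rank $h$ modulo $\fP$. So the $f_j$ are linearly independent in $\fP Y_\fP/\fP^2Y_\fP$. Hence $Y_\fP/\p Y_\fP$ is regular, as claimed.

Apply the claim to $Y=U_e$. The map $\Spec U_e\to\Spec V$ is a homeomorphism and $\p V$ is prime. So the fiber $U_e\otimes\kappa(\p)$ is irreducible as well as regular, and is thus a domain. By flatness, $\p U_e$ is prime. In particular $\m U_e$ is the unique prime over $\m V$, so these are all the maximal ideals of $U_e$. Thus $U_e$ is a generic extension of $T$.

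By Proposition~\ref{pr:limit}, $U$ is a generic extension of $T$. It is regular, since each $T_\m\to U_{\m U}$ is a flat local map whose closed fiber is a field. Applying the claim to $Y=U$ completes the proof.
\end{proof}

\begin{example}
Let $T=k[x]$, with $k$ any field of characteristic $p$, and let $n=1$. Then $U$ is a principal ideal domain whose prime elements are, up to units, exactly the irreducible polynomials of $k[x]$. The differential of such an element generates $\Omega_U=U\,dt_1$ at the corresponding maximal ideal. So all residue fields of $U$ at maximal ideals are perfect. No extension $k[x]\to L[x]$ of the ground field can have both properties when $k$ is imperfect, by \cite[Proposition 6.8]{ES2}.
\end{example}

\section{Covers of singular rings}\label{sec:singular}

Theorem~\ref{thm:regular} passes at once to quotients of $T$. An excellent ring need not be such a quotient, since it need not even have a dualizing complex (see \cite{Ly}). We show that the obstructions lie in Ext modules that Proposition~\ref{pr:saturate} can kill.

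\begin{prop}\label{pr:embed}
Let $R$ be a Noetherian ring of characteristic $p$ such that $H_1(R,R)$ is finitely generated. Suppose that $\Omega_R$ has a finitely generated submodule $Q$ such that $M:=\Omega_R/Q$ is flat and $\Ext^1_R(M,N)=\Ext^2_R(M,N)=0$ for all finitely generated $N$. Then $R\cong T/I$, where $T$ is an $I$-adically complete regular ring of characteristic $p$.
\end{prop}

\begin{proof}
\noindent\textbf{Step 1:} We thicken $R$ so that the differentials become flat. Since $\Ext^1_R(M,Q)=0$, we have $\Omega_R\cong Q\oplus M$. So there is a surjection $\pi:E:=R^r\oplus M\to\Omega_R$ with finitely generated kernel $N$. Let
\[
T_1:=\{(a,x)\in R\times E\mid da=\pi(x)\},
\]
with multiplication $(a,x)(a',x')=(aa',ax'+a'x)$. This is a square-zero extension of $R$ by $N$, so it is Noetherian. The projection $T_1\to E$ is a derivation. It induces a map from the exact sequence $N\to\Omega_{T_1}\otimes R\to\Omega_R\to0$ to the exact sequence $0\to N\to E\to\Omega_R\to0$ which is the identity on $N$ and on $\Omega_R$. Hence $\Omega_{T_1}\otimes R\cong E$.

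\noindent\textbf{Step 2:} We remove the remaining relations one order at a time. Write $T_1=P/J_1$ and $R=P/\ia$ with $P$ a polynomial ring over $\F_p$, so that $\ia^2\subseteq J_1\subseteq\ia$. Let $K$ be the kernel of $\Omega_P\otimes R\to E$. We construct ideals $J_1\supseteq J_2\supseteq\cdots$ such that each $T_n:=P/J_n$ is Noetherian and each map $d:J_n/\ia J_n\to\Omega_P\otimes R$ has image $K$.

Given $J_n$, the kernel of this map is $G_n:=H_1(T_n,R)$, which is finitely generated by Lemma~\ref{lem:kernel} and the hypothesis. Since $\Omega_P\otimes R$ is free, $\Ext^1_R(K,G_n)=\Ext^2_R(E,G_n)=0$. So there is an ideal $J_{n+1}$ with $\ia J_n\subseteq J_{n+1}\subseteq J_n$ and
\begin{equation}\label{eq:split}
J_n/\ia J_n=G_n\oplus(J_{n+1}/\ia J_n),\qquad d:J_{n+1}/\ia J_n\xrightarrow{\ \sim\ }K.
\end{equation}
The ring $T_{n+1}$ is a square-zero extension of $T_n$ by $G_n$, so it is Noetherian.

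\noindent\textbf{Step 3:} We pass to the limit. The isomorphism in \eqref{eq:split} shows that $G_{n+1}=\ia J_n/\ia J_{n+1}$. So $J_{n+1}=\ia J_n+J_{n+2}$, and by iteration $J_{n+1}=\ia J_n+J_m$ for all $m>n$. Induction on $n$ now gives
\[
\ia^{n+1}\subseteq J_n\subseteq\ia^n+J_m\qquad\text{for all }m\geq n.
\]
The Noetherian rings $A_n:=P/(\ia^n+J_n)$ therefore satisfy $A_1=R$ and $A_n=A_m/\ia^nA_m$ for $m\geq n$. Put $T:=\varprojlim A_n$ and $I:=\ker(T\to R)$. By \cite[$0_{\mathrm I}$, 7.2.7 and 7.2.8]{EGA}, $T$ is Noetherian and $I$-adically complete, with $T/I^n=A_n$. The surjections $A_{n+1}\to T_n\to A_n$ exhibit each $T_n$, compatibly, as the quotient of $T$ by an ideal contained in $I^n$.

\noindent\textbf{Step 4:} We show that $T$ is regular. Let $\m$ be a maximal ideal of $T$, with residue field $\kappa$. It contains $I$. The map $K\otimes\kappa\to\Omega_P\otimes\kappa$ is injective because $E$ is flat. So by \eqref{eq:split}, $d$ is injective on the image of $J_{n+1}\otimes\kappa$ in $J_n\otimes\kappa$. In other words, $H_1(T_{n+1},\kappa)\to H_1(T_n,\kappa)$ is zero. Hence $H_1(T,\kappa)\to H_1(T_n,\kappa)$ is zero for all $n$.

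Write $\widehat{T_\m}=C/\ib$ with $(C,\n)$ a power series ring and $\ib\subseteq\n^2$. For $n\geq2$, the completion of $T_n$ at $\m$ is $C/\ib_n$ with $\ib\subseteq\ib_n\subseteq\ib+\n^n\subseteq\n^2$. Completion does not change $H_1(-,\kappa)$. The Jacobi-Zariski sequences for $C\to C/\ib$ and $C\to C/\ib_n$ then identify the zero map above with $\ib/\n\ib\to\ib_n/\n\ib_n$. Thus $\ib\subseteq\n\ib+\n^{n+1}$ for all $n$. By Krull's intersection theorem and Nakayama's lemma, $\ib=0$.
\end{proof}

\begin{thm}\label{thm:Cohen}
Let $R$ be a quasi-excellent ring of characteristic $p$ and finite Krull dimension. There are a faithfully flat \'etale $R$-algebra $R'$ and a strongly generic extension $R''$ of $R'$ such that $R''$ is a quotient of an excellent regular ring of characteristic $p$ and finite Krull dimension.
\end{thm}

\begin{proof}
Take $R'$ and $Q$ from Theorem~\ref{thm:diff}(\ref{it:d1}). Let $R''$ be the extension of $R'$ given by Proposition~\ref{pr:saturate}, with $\lambda$ large enough that $\Omega_{R'}$ has at most $\lambda$ generators. The ring $R''$ is quasi-excellent by Theorem~\ref{thm:diff}(\ref{it:d2}), so $H_1(R'',R'')$ is finitely generated by Lemma~\ref{lem:H1}. In the exact sequence
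\[
0\to(\Omega_{R'}/Q)\otimes R''\to\Omega_{R''}/(Q\otimes R'')\to\Omega_{R''/R'}\to0,
\]
the outer terms are flat and have no higher Ext into finitely generated modules. So the same holds for the middle term, and Proposition~\ref{pr:embed} gives $R''=T/I$ with $T$ regular and $I$-adically complete. By Proposition~\ref{pr:facts}(\ref{it:Gabber}), $T$ is excellent. Since $I$ lies in the Jacobson radical, $\dim T$ is at most $\dim R''$ plus the number of generators of $I$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $R$ be a quasi-excellent ring of characteristic $p$ and finite Krull dimension. Then there is a faithfully flat map $R\to S$ with regular fibers, where $S$ is an $F$-finite Noetherian ring and $\dim S=\dim R$.

This map factors as $R\to R'\to S$, where $R'$ is faithfully flat and \'etale over $R$, and $S$ is a generic extension of $R'$ with regular fibers. In particular, $S$ is an intersection flat semicontent $R'$-algebra, and $\m\mapsto\m S$ is a bijection $\Max R'\to\Max S$. If $R$ is a quotient of an excellent regular ring of characteristic $p$, one can take $R'=R$.
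\end{thm}

\begin{proof}
Take $R\to R'\to R''=T/I$ from Theorem~\ref{thm:Cohen} and $T\to U$ from Theorem~\ref{thm:regular}. Then $S:=U/IU$ is an $F$-finite generic extension of $R''$ with regular fibers, and so it is a generic extension of $R'$. A composite of flat maps of Noetherian rings with regular fibers again has regular fibers \cite[Theorem 23.7]{Mat}. Each map preserves dimension.

If $R=T/I$ to begin with, localize $T$ at $1+I$ to make its dimension finite, and take $S:=U/IU$ directly.
\end{proof}

Since the fibers are regular, $S$ is reduced, normal, Cohen-Macaulay, Gorenstein or regular exactly when $R$ is. The case $R'=R$ includes all affinoid algebras of characteristic $p$. We also obtain a converse to Kunz's theorem.

\begin{cor}\label{cor:Kunz}
For a Noetherian ring $R$ of characteristic $p$, the following are equivalent.
\begin{enumerate}
\item $R$ is quasi-excellent and has finite Krull dimension.
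\item Every module-finite $R$-algebra has a faithfully flat map with regular fibers to an $F$-finite Noetherian ring.
\end{enumerate}
\end{cor}

\begin{proof}
(1) $\Rightarrow$ (2) is Theorem~\ref{thm:main}.

(2) $\Rightarrow$ (1): Let $A$ be a domain that is finite over $R$, with fraction field $L$, and let $A\to S$ be as in (2). By \cite{Ku}, $S$ is excellent and finite-dimensional. So $\dim A<\infty$, and taking for $A$ the quotients by minimal primes gives $\dim R<\infty$. The regular locus of $S$ is the preimage of that of $A$, so the latter is open by \cite[Tag 02JY]{St}.

Let $\p\in\Spec A$, and choose $\fP\in\Spec S$ over it. The ring $S_\fP\otimes_AL$ is regular, so $\widehat{S_\fP}\otimes_AL$ is regular by excellence. It is faithfully flat over $\widehat{A_\p}\otimes_AL$, which is thus regular too. Every base change of a formal fiber of $R$ along a finite field extension is a finite product of rings of this last form. Hence $R$ is a G-ring, and it is quasi-excellent by \cite[Tag 07PC]{St}.
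\end{proof}

\begin{example}\label{ex:etale}
The \'etale cover in Theorem~\ref{thm:main} cannot be omitted. If $S$ is a generic extension of $R$, then $\hgt(\q S/\p S)=\hgt(\q/\p)$ for all primes $\p\subseteq\q$. So if $S$ is $F$-finite, and hence catenary, then $R$ is catenary.

Now let $k=\F_p(y_1,y_2,\dots)$, and let $B$ be the semilocalization of $k[x,y]$ at $(x)$ and $(x-1,y)$. Its residue fields $k(y)$ and $k$ are isomorphic. Gluing the two closed points, as in Nagata's example (cf.\ \cite[IV, 5.6.11]{EGA}), gives a Noetherian local subring $A$ over which $B$ is finite, and $A$ is not universally catenary. It is quasi-excellent by \cite[Theorem 3.1]{Gr}. So some polynomial ring over $A$ is quasi-excellent and finite-dimensional but has no $F$-finite generic extension.
\end{example}

\begin{example}\label{ex:limits}
The fibers cannot in general be made geometrically regular, because a field with an $F$-finite separable extension is itself $F$-finite.

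Nor can $R\to S$ be made to split, so $S$ cannot in general be projective over $R$. Datta and Murayama \cite{DM} give a Tate algebra $R$ with $\Hom_R(R^{1/p},R)=0$. For this ring $S$ is regular and $F$-finite, so $S\to S^{1/p}$ splits. A splitting of $R\to S$ would then split $R\to R^{1/p}$.

Finally, condition (2) of Corollary~\ref{cor:Kunz} is not enough if it is imposed on $R$ alone. Any discrete valuation ring of characteristic $p$, excellent or not, maps with regular fibers to $\overline\kappa[\![x]\!]$, where $\kappa$ is its residue field.
\end{example}

\section{Test ideals as contents}\label{sec:test}

We end by showing how the content function carries results back from $S$ to $R$.

Let $A$ be a reduced Noetherian ring. For $\p\in\Spec A$, let $E_\p$ be the injective hull of $\kappa(\p)$ over $A_\p$, and let $0^*_\p$ be the tight closure of $0$ in $E_\p$. The \emph{big test ideal} is $\tau(A):=\bigcap_{\m\in\Max A}\ann_A0^*_\m$. Say that an ideal $\ft$ \emph{detects tight closure} if $0^*_\p=(0:_{E_\p}\ft)$ for all $\p$. In that case $\ann_{A_\p}0^*_\p=\ft A_\p$ by Matlis duality, so $\tau(A)=\ft$ and $\tau(A_\p)=\ft A_\p$.

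We use two known facts about a reduced $F$-finite Noetherian ring $S$. First, if $c$ is a nonzerodivisor with $S_c$ regular, then some power of $c$ is a big test element for $S$ and for all its completed localizations \cite[Theorem 3.4]{HH89}, \cite{Ho}. Second, $\tau(S)$ detects tight closure, and for such a power $c'$ it is generated by the images of $c'^{1/q}$ under all linear maps $S^{1/q}\to S$, for all $q$ \cite{LS,HT}. This description shows that $\tau(S)$ commutes with \'etale base change.

\begin{lemma}\label{lem:test}
Let $A$ be reduced and quasi-excellent, and let $A\to S$ be faithfully flat with regular fibers, with $S$ Noetherian and $F$-finite. Let $\p\in\Spec A$, and let $\fP$ be a minimal prime of $\p S$. Then $E_\fP=E_\p\otimes S_\fP$, and for $u\in E_\p$ the following are equivalent.
\begin{enumerate}
\item $u\in0^*_\p$.
\item $u$ is in the tight closure of $0$ over $\widehat{A_\p}$.
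\item $u\otimes1\in0^*_\fP$.
\end{enumerate}
If $S$ is Ohm-Rush over $A$, then $\orc(\tau(S))$ detects tight closure.
\end{lemma}

\begin{proof}
The first assertion holds because the closed fiber of $A_\p\to S_\fP$ is a field. Choose a nonzerodivisor $c\in A$ with $A_c$ regular. Then $S$ is reduced and $S_c$ is regular. After passing to a power, $c$ is a big test element for $\widehat{S_\fP}$. Each of the three conditions puts $u\otimes1$ in the tight closure of $0$ over $\widehat{S_\fP}$, by flatness. So each implies that $c(u\otimes1)^q=0$ for all $q$. By faithful flatness $cu^q=0$ for all $q$, and this implies all three conditions.

Let $\ia:=\ann_Au$. By the equivalence, $u\in0^*_\p$ if and only if $\tau(S)\subseteq\ia S_\fP$ for every minimal prime $\fP$ of $\p S$. The ideal $\ia$ is $\p$-primary if $u\neq0$, and $S/\p S$ is reduced. So by flatness, these $\fP$ include all associated primes of $S/\ia S$. The condition is therefore equivalent to $\tau(S)\subseteq\ia S$, that is, to $\orc(\tau(S))\,u=0$.
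\end{proof}

\begin{thm}\label{thm:test}
Let $R$ be reduced, and let $R\to R'\to S$ be as in Theorem~\ref{thm:main}. Then
\[
\tau(R)R'=\orc(\tau(S)),
\]
where the content is taken over $R'$. For every prime $\p$ of $R$ we have $\tau(R_\p)=\tau(R)R_\p$ and $\tau(\widehat{R_\p})=\tau(R)\widehat{R_\p}$.
\end{thm}

\begin{proof}
Put $\ft':=\orc(\tau(S))$, and let $A$ be an \'etale $R'$-algebra. Lemma~\ref{lem:test} applies to $A\to S\otimes_{R'}A$. Both $\tau(S)$ and the content function commute with this base change, so $\ft'A$ detects tight closure over $A$. In particular, the two extensions of $\ft'$ to $R'\otimes_RR'$ agree. By faithfully flat descent, $\ft'=\ft R'$ for an ideal $\ft$ of $R$.

Given $\p$, choose $\p'\in\Spec R'$ over it. The prime $\fP:=\p'S$ is minimal over $\p S$. Applying Lemma~\ref{lem:test} to both $R$ and $R'$, we find that $u\in0^*_\p$ if and only if $u\otimes1\in0^*_{\p'}$, which happens if and only if $\ft u=0$. So $\ft$ detects tight closure over $R$. This gives the first two formulas, and the third follows from the equivalence of (1) and (2) in Lemma~\ref{lem:test}.
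\end{proof}

For an ideal $\ib$ of an excellent regular domain, there is a smallest ideal $\ib^{[1/q]}$ among those $J$ with $\ib\subseteq J^{[q]}$, by Corollary~\ref{cor:Frob}. As in \cite{BMS}, put $\tau(\ia^s):=\bigcup_q(\ia^{\lceil sq\rceil})^{[1/q]}$, and call $s>0$ an \emph{$F$-jumping number} of $\ia$ if $\tau(\ia^{s'})\neq\tau(\ia^s)$ for all $0\leq s'<s$.

\begin{cor}\label{cor:jump}
Let $\ia$ be a nonzero ideal in an excellent regular domain $T$ of characteristic $p$ and finite Krull dimension. Then the $F$-jumping numbers of $\ia$ are rational and have no limit point.
\end{cor}

\begin{proof}
Take $U$ from Theorem~\ref{thm:regular}. For ideals $\ib,J$ of $T$, faithful flatness gives
\[
\ib\subseteq J^{[q]}\iff(\ib U)^{[1/q]}\subseteq JU\iff\orc\big((\ib U)^{[1/q]}\big)\subseteq J.
\]
Hence $\tau(\ia^s)=\orc(\tau((\ia U)^s))$ for all $s$, and every $F$-jumping number of $\ia$ is one of $\ia U$. In an $F$-finite regular domain, the $F$-jumping numbers of an ideal are rational and have no limit point \cite{ST}.
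\end{proof}

\end{document}
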